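\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ent}{Ent}

\title[Total variation and large characters]{Total variation and large characters for random unitary representations of surface groups}
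\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma_g$ be the fundamental group of a closed orientable surface of genus $g\ge2$, and let $\phi:\Gamma_g\to\SU(n)$ be drawn from the Atiyah--Bott--Goldman measure. Magee proved that $\phi(\gamma)$ has bounded expected trace as $n\to\infty$ whenever $\gamma\neq\id$. We prove that if $\gamma$ is moreover not a proper power, then the conjugacy class of $\phi(\gamma)$ is within $O(1/n)$ of that of a Haar random matrix in total variation. Distinct primitive closed geodesics, filling or not, are asymptotically independent in the same sense. We also prove that $|\E\chi(\phi(\gamma))|\le\chi(1)^{-c}$ for every irreducible character of dimension at most $e^{\delta n^2}$. The rate $1/n$, the norm, and the exponent $n^2$ are best possible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

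By Voiculescu's theorem on asymptotic freeness \cite{Voi}, a non-trivial word in independent $n\times n$ Haar unitary matrices has expected trace $o(n)$. Magee \cite{Mag1,Mag2} found the counterpart of this fact for closed surfaces. Fix $g\ge2$, let $\Sigma_g$ be the closed orientable surface of genus $g$, and let
\[
\Gamma_g=\pi_1(\Sigma_g)=\langle a_1,b_1,\dots,a_g,b_g\mid[a_1,b_1]\cdots[a_g,b_g]\rangle .
\]
The conjugacy classes of irreducible representations $\phi:\Gamma_g\to\SU(n)$ form a symplectic manifold of finite volume \cite{AB,Gol}. Its normalized volume is the \emph{Atiyah--Bott--Goldman measure}, and $\E_{g,n}$ denotes the corresponding expectation.

\begin{thm}[Magee {\cite[Thm.~1.2]{Mag2}}]\label{thm:magee}
If $\gamma\in\Gamma_g$ and $\gamma\ne\id$, then $\E_{g,n}[\Tr\phi(\gamma)]=O_\gamma(1)$ as $n\to\infty$.
\end{thm}

Thus one bounded test function, namely $\frac1n\Tr$, cannot tell $\phi(\gamma)$ from a Haar random matrix beyond an error $O(1/n)$. \emph{Our main result is that, unless $\gamma$ is a proper power, no bounded test function can.}

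Call $\gamma\in\Gamma_g$ \emph{primitive} if it is neither the identity nor a proper power. Call $(\gamma_1,\dots,\gamma_m)$ \emph{admissible} if every $\gamma_i$ is primitive and $\gamma_i$ is not conjugate to $\gamma_j^{\pm1}$ for $i\ne j$. For such a tuple put
\[
W=(\phi(\gamma_1),\dots,\phi(\gamma_m))\in\SU(n)^m .
\]
If $f$ is a class function on the group $\SU(n)^m$, that is, a function of the $m$ spectra, then $f(W)$ is a well-defined random variable. We write $\mu$ for probability Haar measure.

\begin{thm}\label{thm:main}
Let $g\ge2$ and let $(\gamma_1,\dots,\gamma_m)$ be admissible. Uniformly over all measurable class functions $f$ on $\SU(n)^m$ with $|f|\le1$,
\[
\E_{g,n}[f(W)]=\int f\,d\mu+O\Big(\frac1n\Big).
\]
More precisely, there is a polynomial $P$, independent of $n$, in the functions $\Tr(U_i^j)$ of $(U_1,\dots,U_m)\in\SU(n)^m$, $j\in\Z\setminus\{0\}$, such that with the same uniformity
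\[
\E_{g,n}[f(W)]=\int f\Big(1+\frac Pn\Big)d\mu+O\Big(\frac1{n^2}\Big).
\]
The implied constants depend only on $g$ and $\gamma_1,\dots,\gamma_m$.
\end{thm}

Nothing is assumed about how the curves $\gamma_i$ lie on the surface. Any of them may fill it.

Our second result improves Theorem \ref{thm:magee} in another direction. It replaces the trace by characters whose dimension is exponential in $n^2$, and boundedness by decay.

\begin{thm}\label{thm:char}
Let $g\ge2$ and let $(\gamma_1,\dots,\gamma_m)$ be admissible. There are $c,\delta>0$ and $n_0$ such that for $n\ge n_0$, every irreducible character $\chi$ of $\SU(n)^m$ with $\chi(1)\le e^{\delta n^2}$ satisfies
\[
|\E_{g,n}[\chi(W)]|\le\chi(1)^{-c}.
\]
\end{thm}

\subsection{Consequences and sharpness}

The function $U\mapsto f(U^k)$ is bounded by $\|f\|_\infty$ for every $k$. Also $|\int_{\SU(n)}\Tr(U^k)\,d\mu|\le1$ for $k\neq0$. So Theorem \ref{thm:main} gives the following.

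\begin{cor}
Let $\gamma$ be primitive. Uniformly in $k\in\Z\setminus\{0\}$ and in the bounded measurable class function $f$,
\[
\E_{g,n}[f(\phi(\gamma^k))]=\int_{\SU(n)}f(U^k)\,d\mu(U)+O_\gamma\Big(\frac{\|f\|_\infty}n\Big).
\]
In particular, $\sup_{k\ne0}\sup_{n\ge2}|\E_{g,n}[\Tr\phi(\gamma^k)]|<\infty$.
\end{cor}

Every non-identity element is a power of a primitive one, so this contains Theorem \ref{thm:magee}. Theorem \ref{thm:main} also transfers to $\phi(\gamma)$, for primitive $\gamma$, every limit in distribution known for the spectrum of a Haar random element of $\SU(n)$. This includes local eigenvalue statistics, extreme gaps, and the characteristic polynomial. The limits attached to different members of an admissible tuple are independent.

By the \emph{law} of $\phi(\gamma)$ we mean the conjugation-invariant measure on $\SU(n)$ with the same distribution of conjugacy classes. The next proposition shows that the rate and the $L^1$ norm in Theorem \ref{thm:main}, and the exponent $n^2$ in Theorem \ref{thm:char}, cannot be improved.

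\begin{prop}\label{prop:sharp}
Let $g\ge2$.
\begin{enumerate}
\item The total variation distance between the law of $\phi([a_1,b_1])$ and $\mu$ is $\asymp1/n$ as $n\to\infty$.
\item For every $p>1$ there is a primitive $\gamma$ such that for no $n\ge2$ does the law of $\phi(\gamma)$ have a density in $L^p(\mu)$.
\item There are a primitive $\gamma$ and $C>0$ such that for every $n\ge4$, some irreducible character with $\chi(1)\le e^{Cn^2}$ has $|\E_{g,n}[\chi(\phi(\gamma))]|\ge e^{n^2}$.
\end{enumerate}
\end{prop}

\subsection{Related works and further questions}

Magee \cite{Mag1} showed that $\E_{g,n}[\Tr\phi(\gamma)]$ has an asymptotic expansion in $1/n$. The closest later work is that of Dahlqvist \cite{Dah}, who proved that $\frac1n\Tr\phi(\gamma)\to0$ in $L^2$ for $\gamma\neq\id$ and also treated the Yang--Mills measure. The proofs in \cite{Mag2,Dah} use traceless tensors and Dehn's algorithm, and ours use neither. We start from a sum over labelings of faces by representations. Such sums go back to Witten \cite{Wit}, and L\'evy \cite{Lev} made them explicit for products of standard traces. What we add is an estimate of the terms by hyperbolic areas that holds for all representations.

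For words in independent Haar unitaries, Mingo, \'Sniady and Speicher \cite{MSS} proved that finitely many traces are asymptotically Gaussian. Magee and de la Salle \cite{MdlS} proved that a fixed stable character, evaluated at a non-power word, has expectation bounded by a negative power of its dimension. They also proved strong convergence in representations of dimension up to $\exp(n^a)$, for a small $a>0$. Avni, Glazer, Keevash and Lifshitz \cite{AGKL} proved the bound $\chi(1)^{1-\epsilon}$ for the expectation of every irreducible character at a non-trivial word. They also showed that the convolution of two non-trivial word measures tends to Haar measure in total variation. Cutting Young diagrams into hooks in the range $\chi(1)\le e^{\delta n^2}$ is a feature of their work as well, and Lemma \ref{lem:mult} is in that spirit.

Section \ref{sec:poly} adapts existing techniques. These are the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTvH}, the use of rapid decay in \cite{MdlS}, and the count of proper powers by Magee, Puder and van Handel \cite{MPvH}, who studied permutation representations of $\Gamma_g$.

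We leave two questions open. We do not determine the best exponent $c$ in Theorem \ref{thm:char}. We also do not continue the expansion in Theorem \ref{thm:main} to higher orders; the obstacle is the error term in Proposition \ref{prop:gap}.

\subsection{Overview of paper}

After the background in \S\ref{sec:back}, we prove Theorem \ref{thm:char} in \S\ref{sec:geo}. The idea is to integrate on the graph drawn by the closed geodesics themselves, so that the Gauss--Bonnet formula applies.

By Proposition \ref{prop:sharp}(2), Theorem \ref{thm:main} cannot be proved by summing squares of Fourier coefficients. Instead, in \S\ref{sec:ibp} we show by integration by parts that the law of $W$ has a very regular density once an event of probability $O(n^{-2})$ is removed. The estimates needed for this are prepared in \S\ref{sec:poly}. In \S\ref{sec:main} we combine the regularity with Theorem \ref{thm:char} to prove Theorem \ref{thm:main}, and then we prove Proposition \ref{prop:sharp}.

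\subsection{Notation}

We put $G=\SU(n)$ with $n\ge2$, $\Gamma=\Gamma_g$ and $\E=\E_{g,n}$, and $\PP$ is the corresponding probability. Integrals and norms $\|\cdot\|_p$ on powers of $G$ refer to $\mu$. We fix a hyperbolic metric on $\Sigma_g$, so that $\Gamma$ acts on $\mathbb H^2$. The left regular representation of $\Gamma$ is $\reg$.

Let $\F$ be the free group on $a_1,b_1,\dots,a_g,b_g$, let $R=[a_1,b_1]\cdots[a_g,b_g]\in\F$, and let $N=\ker(\F\to\Gamma)$. A point $x=(x_e)\in G^{2g}$, indexed by the generators $e$, assigns a matrix $w(x)$ to each $w\in\F$. We often write just $w$ for it. Put $\HH=\{x:R(x)=I\}$. A function on $G^{2g}$ is \emph{invariant} if simultaneous conjugation preserves it. A \emph{polynomial} on $G^{2g}$ is a polynomial in the matrix entries and their conjugates. The coefficient of $u$ in a group ring element $a$ is $a(u)$.

The notations $f\ll h$ and $f=O(h)$ both mean $|f|\le Ch$. Constants never depend on $n$, but may depend on $g$, the metric, and the $\gamma_i$.

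\section{Background}\label{sec:back}

\subsection{Representation theory of $\SU(n)$}

We index the irreducible representations $(\rho_\lambda,V_\lambda)$ of $G$ by signatures $\lambda_1\ge\dots\ge\lambda_n$, normalized by $\lambda_{\lceil n/2\rceil}=0$. The character is $\chi_\lambda$ and the dimension is $d_\lambda$. The positive and the negative entries of $\lambda$ define Young diagrams $\lambda^+$ and $\lambda^-$, each with at most $n/2$ rows.

The \emph{level} of $\lambda$ is $|\lambda|=\sum_i|\lambda_i|$. A median minimizes $s\mapsto\sum_i|\lambda_i-s|$, so the level is the least $k+\ell$ such that $V_\lambda$ occurs in $(\C^n)^{\otimes k}\otimes((\C^n)^\vee)^{\otimes\ell}$. Hence $d_\lambda\le n^{|\lambda|}$, and level is subadditive under tensor products. We use the same notation for $\lambda=(\lambda^{(1)},\dots,\lambda^{(m)})$ on $G^m$, where dimensions multiply and levels add.

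It is standard that $V_\alpha\otimes V_\beta$ has at most $\min(d_\alpha,d_\beta)$ irreducible constituents, counted with multiplicity. By duality,
\begin{equation}\label{eq:multtriv}
\dim\Hom_G(V_\lambda,V_\alpha\otimes V_\beta)\le d_\lambda .
\end{equation}

\begin{lem}\label{lem:dim}
Let $\nu\in\{\lambda^+,\lambda^-\}$.
\begin{enumerate}
\item $\log d_\lambda\ge\frac n2\sum_i\log(1+\nu_i/n)$.
\item If $\nu$ contains a $k\times k$ square and $1\le k\le n/4$, then $\log d_\lambda\ge k^2\log\frac n{8k}$.
\item If $n$ exceeds an absolute constant, then $d_\lambda\ge n^{\min(|\lambda|,\sqrt n)/6}$.
\end{enumerate}
\end{lem}

\begin{proof}
By duality we may take $\nu=\lambda^+$. Weyl's formula reads $d_\lambda=\prod_{i<j}\big(1+\frac{\lambda_i-\lambda_j}{j-i}\big)$. Keeping only the factors with $i<\lceil n/2\rceil\le j$ gives (1).

The formula also shows that $d_\lambda\ge s_\nu(1^n)$, the number of semistandard tableaux of shape $\nu$ with entries at most $n$. Let $\nu'\subset\nu$. A tableau of shape $\nu'$ with entries at most $\lceil n/2\rceil$ extends to shape $\nu$ if we write $\lceil n/2\rceil+i$ in the new boxes of row $i$. The hook-content formula therefore gives
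\[
d_\lambda\ge\prod_{\square\in\nu'}\frac{\lceil n/2\rceil+\mathrm{content}(\square)}{\mathrm{hook}(\square)} .
\]
Taking $\nu'$ to be the square gives (2). For (3), let $\nu$ be the larger of $\lambda^\pm$, and take any $\nu'$ with $\lceil\frac12\min(|\lambda|,\sqrt n)\rceil$ boxes. Each factor is then at least $\frac12\sqrt n-1\ge n^{1/3}$.
\end{proof}

\subsection{The Weingarten calculus}\label{sec:wg}

For $n>2B$, the signatures of level at most $B$ correspond to the pairs of diagrams with at most $B$ boxes in total. Koike's formula \cite{Koi} states that
\[
\chi_\lambda(U)=\sum_\nu(-1)^{|\nu|}s_{\lambda^+/\nu}(U)\,s_{\lambda^-/\nu^t}(U^{-1}).
\]
It expresses $\chi_\lambda$ as a polynomial in the $\Tr(U^j)$, $j\ne0$, that is independent of $n$ and has degree at most $|\lambda|$ in $U^{\pm1}$. Changing the signs of all the $\Tr(U^j)$ transposes $\lambda^\pm$ and multiplies by $(-1)^{|\lambda|}$. Since $d_\lambda=\chi_\lambda(I)$, the function
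\[
\delta_B(U)=\sum_{|\lambda|\le B}d_\lambda\chi_\lambda(U)
\]
is an \emph{even} polynomial in the variables $n$ and $\Tr(U^j)$.

Let $w_1,\dots,w_s\in\F$ have total length at most $\ell<n$. The integral of $\prod_i\Tr w_i$ is the same over $G^{2g}$ as over $\U(n)^{2g}$. Indeed, either the integrand is unchanged when the matrices are multiplied by scalars, or both integrals vanish. By the Weingarten formula \cite[Cor.~2.4]{CS} this integral is a rational function $r(n)$, and
\begin{equation}\label{eq:wg}
r(n)\prod_{|j|\le\ell}(n+j)^{2g\ell}\ \text{ is a polynomial},\qquad r(-n)=(-1)^sr(n).
\end{equation}
The parity holds because the exponents in the expansion of $r$ at infinity are Euler characteristics of orientable surfaces with $s$ boundary components \cite{MP}.

We also use two facts from \cite{DS}. For fixed $j\neq0$, every moment of $|\Tr U^j|$ under $\mu$ is bounded in $n$, and $\int|\Tr U^j|^2\to|j|$.

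\subsection{The heat semigroup}

Give $\mathfrak g=\mathfrak{su}(n)$ the inner product $\langle X,Y\rangle=-\Tr XY$. Sums over $\xi$ run over an orthonormal basis of $\mathfrak g$. For all matrices $X,Y$,
\begin{equation}\label{eq:magic}
\begin{aligned}
\sum_\xi\Tr(X\xi)\Tr(Y\xi)&=-\Tr(XY)+\tfrac1n\Tr X\Tr Y,\\
\sum_\xi\Tr(X\xi Y\xi)&=-\Tr X\Tr Y+\tfrac1n\Tr(XY).
\end{aligned}
\end{equation}
Let $\Delta$ be the Laplacian of $G^m$, and put $L=\Delta/n$ and $S_t=e^{tL}$. Then $L\chi_\lambda=-\kappa_\lambda\chi_\lambda$, where for $m=1$
\[
n\kappa_\lambda=\sum_i\lambda_i^2-\frac1n\Big(\sum_i\lambda_i\Big)^2+\sum_{i<j}(\lambda_i-\lambda_j).
\]
The last sum lies between $n|\lambda|/2$ and $n|\lambda|$. So for every $m$,
\begin{equation}\label{eq:casimir}
|\lambda|/2\le\kappa_\lambda\le|\lambda|+|\lambda|^2/n .
\end{equation}
The Ricci curvature of $G^m$ is $n/2$. The theorems of Bakry--\'Emery and Gross \cite[Ch.~5]{BGL} give
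\begin{equation}\label{eq:lsi}
\Ent(f^2)\le\frac4n\int|\nabla f|^2,\qquad\|S_tf\|_{1+e^t}\le\|f\|_2 ,
\end{equation}
where $\Ent(h)=\int h\log(h/\int h)$. In particular,
\begin{equation}\label{eq:charLp}
\|\chi_\lambda\|_p\le(p-1)^{2|\lambda|}\qquad(p\ge2,\ |\lambda|\le n).
\end{equation}

\subsection{Witten zeta functions and the Atiyah--Bott--Goldman measure}

Let $\zeta(s;n)=\sum_\lambda d_\lambda^{-s}$, summed over the irreducible representations of $G$. Guralnick, Larsen and Manack \cite[Thm.~2]{GLM} proved that
\begin{equation}\label{eq:glm}
\zeta(s;n)\to1\quad\text{as }n\to\infty,\text{ for each fixed }s>0 .
\end{equation}
The series $\zeta(2;n)$ converges for every $n\ge2$. We abbreviate $\zeta=\zeta(2g-2;n)$. Let $Q_t=\sum_\lambda e^{-t\kappa_\lambda}d_\lambda\chi_\lambda$ be the heat kernel of $G$. Sengupta's theorem \cite[Thm.~1]{Sen} (see also \cite[\S2.7]{Mag1}) says that every continuous invariant $\Phi$ on $G^{2g}$ satisfies
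\begin{equation}\label{eq:sengupta}
\E[\Phi]=\zeta^{-1}\lim_{t\to0}\int\Phi\,Q_t(R).
\end{equation}
We need a version of the tail estimate of \cite{Mag1} that is uniform in $\Phi$.

\begin{lem}\label{lem:tail}
There is $C=C(g)$ such that every polynomial $\Phi$ of degree at most $q$ on $G^{2g}$ satisfies
\[
\Big|d_\lambda\int\Phi\,\chi_\lambda(R)\Big|\le n^{Cq}\|\Phi\|_\infty\,d_\lambda^{-2}\qquad\text{for all }\lambda.
\]
If $\Phi$ is also invariant, then $\E[\Phi]=\zeta^{-1}\sum_\lambda d_\lambda\int\Phi\,\chi_\lambda(R)$.
\end{lem}

\begin{proof}
The polynomials of degree at most $q$ on $G$ form a space of dimension $K=\sum_{|\alpha|\le q}d_\alpha^2\le n^{4q}$, and its $L^2$-unit vectors are bounded by $\sqrt K$. Expand $\Phi$ in an orthonormal product basis. At the cost of a factor $K^{3g}\|\Phi\|_\infty$, we may then assume that $\Phi=\prod_ef_e(x_e)$, where each $f_e$ has degree at most $q$ and $|f_e|\le1$. Write $\rho=\rho_\lambda$ and $d=d_\lambda$. Then $\int\Phi\chi_\lambda(R)=\Tr(T_1\cdots T_g)$, and each $T_i$ has the form
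\[
T=\iint f(x)f'(y)\rho(xyx^{-1}y^{-1})\,dx\,dy .
\]

The map $Y\mapsto\int f(x)\rho(x)Y\rho(x)^{-1}dx$ is a contraction for the Hilbert--Schmidt norm. Its image lies in the sum of the isotypic components of $\mathrm{End}(V_\lambda)$ of level at most $q$. By \eqref{eq:multtriv}, this invariant subspace has an orthonormal basis $(A_j)$ with at most $K$ elements. The operator $\sum_jA_jA_j^*$ commutes with $G$, so it is a scalar, and hence $\|A_j\|_{\rm op}\le\sqrt{K/d}$. Write the map as $Y\mapsto\sum_jA_j\Tr(B_jY)$ with $\|B_j\|_{\rm HS}\le1$. Then
\[
T=\sum_jA_j\int f'(y)\Tr(B_j\rho(y))\,\rho(y)^{-1}dy .
\]
By Schur orthogonality, $\|\Tr(B_j\rho(\cdot))\|_2\le d^{-1/2}$, and $\|\int h\rho^{-1}\|_{\rm HS}\le d^{-1/2}\|h\|_2$ for every function $h$. Thus $\|T\|_{\rm HS}\le(K/d)^{3/2}$. Since also $\|T\|_{\rm op}\le1$ and $g\ge2$, we get $|\Tr(T_1\cdots T_g)|\le(K/d)^3$. This proves the bound. The last assertion follows from \eqref{eq:sengupta} by dominated convergence.
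\end{proof}

\section{Integration along geodesics}\label{sec:geo}

\subsection{Setup and motivation}

Let $(\gamma_1,\dots,\gamma_m)$ be admissible. The corresponding oriented closed geodesics $c_1,\dots,c_m$ are primitive and have distinct images. Add finitely many other oriented primitive closed geodesics, all images being distinct, so that the union $X$ cuts $\Sigma_g$ into discs. We regard $X$ as a graph whose vertices are the crossing points. Each edge is traversed exactly once, by exactly one geodesic, and this orients it. Each face $f$ is a geodesic polygon, whose area we denote by $A(f)$.

Fix an irreducible representation $\lambda$ of $G^m$. For an edge $e$, put $\lambda(e)=\lambda^{(i)}$ if $e$ lies on $c_i$, and let $\lambda(e)$ be trivial otherwise. A \emph{labeling} $\alpha$ assigns an irreducible representation of $G$ to each face. If $e^l$ and $e^r$ are the faces to the left and right of $e$, put
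\[
M_e(\alpha)=\dim\big(V_{\alpha(e^l)}\otimes V_{\lambda(e)}\otimes V_{\alpha(e^r)}^\vee\big)^G .
\]
The key estimate of this section is the following.

\begin{prop}\label{prop:area}
For every $n\ge2$ and every $\lambda$,
\[
|\E[\chi_\lambda(W)]|\le\sum_\alpha\ \prod_fd_{\alpha(f)}^{-A(f)/2\pi}\prod_eM_e(\alpha).
\]
\end{prop}

Every dimension appears here with a negative exponent. Theorem \ref{thm:char} will follow once we know that the multiplicities are small compared with the dimensions.

\subsection{Proof of Proposition \ref{prop:area}}

Put independent Haar random matrices $y_e$ on the edges of $X$, and write $y(\cdot)$ for their product along a closed path. Let
\[
I(\alpha)=\int\prod_{i=1}^m\chi_{\lambda^{(i)}}(y(c_i))\prod_f\chi_{\alpha(f)}(y(\partial f))\,dy .
\]
Number the faces $f_0,\dots,f_r$. We claim that
\begin{equation}\label{eq:statesum}
\E[\chi_\lambda(W)]=\zeta^{-1}\sum_{\alpha(f_0)}\ \sum_{\alpha(f_1),\dots,\alpha(f_r)}I(\alpha)\prod_fd_{\alpha(f)} .
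\end{equation}
The graph $X$ is a deformation retract of $\Sigma_g$ punctured once in each face. So $\pi_1(X)$ has a free basis $a_1,b_1,\dots,a_g,b_g,z_1,\dots,z_r$ with the following properties. The first $2g$ elements map to the generators of $\Gamma$. The element $z_j$ is conjugate to $\partial f_j$. The loop $\partial f_0$ becomes conjugate to $R^{\pm1}$ when all the $z_j$ are killed. The holonomies along any free basis are independent and Haar distributed.

For a polynomial $h$ on $G$ we have $\sum_\alpha d_\alpha\int h\chi_\alpha=h(I)$, and only finitely many terms are non-zero. So the inner sum in \eqref{eq:statesum} is finite, and its effect is to set every $z_j$ equal to $I$. What remains is the series of Lemma \ref{lem:tail}. This proves the claim.

We now bound $I(\alpha)$. Write every trace as a sum over matrix indices in orthonormal bases. The variable $y_e$ enters through a single matrix entry of $\rho_{\alpha(e^l)}\otimes\rho_{\lambda(e)}\otimes\bar\rho_{\alpha(e^r)}$. The three row indices of this entry belong to the initial vertex of $e$, and the three column indices belong to the terminal vertex. Integration over $y_e$ gives the orthogonal projection onto the invariants. This is $\sum_TT\otimes\bar T$, summed over an orthonormal basis of invariant tensors. Hence $I(\alpha)$ is a sum of $\prod_eM_e(\alpha)$ terms, and each term is a product of one number per vertex.

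Consider a vertex of valence $2s$. Its half-edges carry unit tensors $T_1,\dots,T_{2s}$ in cyclic order, each with three indices. The tensors $T_j$ and $T_{j+1}$ share the index of the corner between them. Let $d_j$ be the dimension of the label of that corner, and let $\theta_j$ be its angle. Geodesics pass straight through the vertex. So $T_j$ shares its third index with $T_{j+s}$, and
\[
\theta_{j+s}=\theta_j,\qquad\theta_1+\dots+\theta_s=\pi .
\]
The number attached to the vertex is the full contraction of $T_1,\dots,T_{2s}$.

By Schur's lemma, contracting $T_j$ with $\bar T_j$ along two of the three indices gives $I/d$, where $d$ is the range of the third index. Consequently, contracting any tensor with $T_j$ along one index of range $d$ multiplies its Euclidean norm by $d^{-1/2}$.

Fix $i\le s$ and cut the cycle at the corners $i$ and $i+s$. This leaves two chains, $T_{i+1},\dots,T_{i+s}$ and $T_{i+s+1},\dots,T_{i+2s}$. Contract each chain along its internal corners. Every remaining index joins one chain to the other. By Cauchy--Schwarz, the number attached to the vertex has modulus at most
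\[
\prod_{j\ne i,\,i+s}d_j^{-1/2}.
\]
The geometric mean of these $s$ bounds, with weights $\theta_i/\pi$, is
\[
\prod_{j=1}^{2s}d_j^{-(\pi-\theta_j)/2\pi}.
\]
By Gauss--Bonnet, the exterior angles $\pi-\theta$ of a face $f$ add up to $2\pi+A(f)$. Multiplying over all vertices gives
\[
|I(\alpha)|\le\prod_eM_e(\alpha)\prod_fd_{\alpha(f)}^{-1-A(f)/2\pi}.
\]
The proposition follows from \eqref{eq:statesum} and $\zeta\ge1$. \qed

\subsection{Multiplicities}

\begin{lem}\label{lem:mult}
For every $\epsilon\in(0,1)$ there is $\delta>0$ with the following property. If $D=\max(d_\alpha,d_\beta)\le e^{\delta n^2}$, then $V_\alpha\otimes V_\beta$ has at most $D^\epsilon$ irreducible constituents, counted with multiplicity.
\end{lem}

\begin{proof}
Let $k$ be the side of the largest square contained in one of the four diagrams $\alpha^\pm,\beta^\pm$. We may assume $k\ge1$. We use twice that $\log(1+t)\ge t/2$ on $[0,1]$. First, Lemma \ref{lem:dim}(1) gives $k\le2\sqrt\delta\,n$. For small $\delta$, Lemma \ref{lem:dim}(2) then gives
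\begin{equation}\label{eq:durfee}
k^2\le\frac{\log D}{\log(1/(16\sqrt\delta))}.
\end{equation}

Cut each of the four diagrams into its first $k$ rows and the at most $k$ columns below them. The representation $V_\alpha$ occurs in $V_{\alpha^+}\otimes V_{\alpha^-}^\vee$, and similarly for $\beta$. So by Pieri's rules, $V_\alpha\otimes V_\beta$ embeds in $E_1\otimes\dots\otimes E_{8k}$. Here $E_i$ is a symmetric or exterior power of $\C^n$ or of its dual, whose degree $t_i\ge0$ is the length of the corresponding row or column. The rows below the $k$th have length at most $k$. So Lemma \ref{lem:dim}(1), applied to the four diagrams, gives
\begin{equation}\label{eq:degrees}
\sum_in\log(1+t_i/n)\le16\log D .
\end{equation}

Decompose $E_1\otimes\dots\otimes E_{8k}$ under $\U(n)$, one factor at a time. By Pieri's rules and induction, a signature $\lambda$ that appears after $s$ factors has $\lambda_{s+1}\le s$ and $\lambda_{n-s}\ge-s$. Its entries therefore take at most $K=33k$ distinct values. The product of such a representation with $E_i$ is multiplicity-free, and each constituent is determined by the total change in each block of equal entries. Hence this product has at most $\binom{t_i+K}K\le(e(1+t_i/K))^K$ constituents.

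Put $M=32/\epsilon$. If $\delta$ is small, then $MK\le n$. The function $y\mapsto y\log(1+t/y)$ is increasing, so
\[
K\log\Big(1+\frac tK\Big)\le K\log M+K\log\Big(1+\frac t{MK}\Big)\le K\log M+\frac nM\log\Big(1+\frac tn\Big).
\]
By \eqref{eq:degrees}, the logarithm of the total number of constituents is at most
\[
264k^2(1+\log M)+\tfrac\epsilon2\log D .
\]
By \eqref{eq:durfee}, this is at most $\epsilon\log D$ when $\delta$ is small enough.
\end{proof}

\subsection{Proof of Theorem \ref{thm:char}}

Let $a\in(0,1)$ be a lower bound for the numbers $A(f)/2\pi$, and suppose that $X$ has $E$ edges and $F$ faces. Put $\epsilon=a/4E$. Let $\delta_0$ be given by Lemma \ref{lem:mult}, and put $\delta=\epsilon\delta_0$. Let $\lambda$ be non-trivial with $d_\lambda\le e^{\delta n^2}$.

Consider a non-zero term in Proposition \ref{prop:area}, and put $D=\max_fd_{\alpha(f)}$. The number $M_e(\alpha)$ is the multiplicity of $V_{\lambda(e)}$ in $V_{\alpha(e^l)}^\vee\otimes V_{\alpha(e^r)}$. Every $c_i$ contains an edge, so $d_\lambda\le D^{2m}$. In particular, not all the labels are trivial.

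We also have $M_e(\alpha)\le D^\epsilon$. If $D\le e^{\delta_0n^2}$ this is Lemma \ref{lem:mult}. Otherwise it follows from \eqref{eq:multtriv}, because $d_\lambda\le e^{\epsilon\delta_0n^2}\le D^\epsilon$. The term is therefore at most $D^{-a/4}\prod_fd_{\alpha(f)}^{-a/2}$. Summing over $\alpha$ gives
\[
|\E[\chi_\lambda(W)]|\le d_\lambda^{-a/8m}\big(\zeta(a/2;n)^F-1\big).
\]
By \eqref{eq:glm}, the theorem holds with $c=a/8m$. \qed

\begin{cor}\label{cor:moments}
For fixed $u_1,\dots,u_s\in\Gamma\setminus\{\id\}$, we have $\E[\prod_j\Tr\phi(u_j)]=O(1)$. If $v$ is primitive and $k\ge1$, then $\E|\Tr\phi(v^k)|^2\to k$.
\end{cor}

\begin{proof}
The $u_j$ are conjugate to non-zero powers of the members of some admissible tuple. So the product equals $h(W)$, where $h$ is a fixed product of traces of non-zero powers. This $h$ involves boundedly many characters, all of bounded level, and $\|h\|_2=O(1)$ by \S\ref{sec:wg}. Theorem \ref{thm:char} gives $\E[h(W)]=\int h+o(1)$, and both statements follow.
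\end{proof}

\section{Trace polynomials}\label{sec:poly}

\subsection{Effective expansions}

A \emph{trace polynomial} is a finite linear combination, with coefficients independent of $n$, of monomials
\begin{equation}\label{eq:monomial}
n^k\Tr w_1\cdots\Tr w_s,\qquad k\in\Z,\ w_i\in\F .
\end{equation}
It defines a function on $G^{2g}$ for each $n$. Let $D\ge0$ and $q\ge1$ be integers. We say that a trace polynomial has \emph{type} $(D,q,M)$ if all its monomials have $k\ge-D$ and $\sum|w_i|\le q$, and it is bounded by $Mn^D$ on $G^{2g}$ for every $n\ge2$.

\begin{prop}\label{prop:poly}
Every trace polynomial $\Phi$ has an asymptotic expansion $\E[\Phi]\sim\sum_ja_j(\Phi)n^{-j}$ in integer powers of $n$. If $k+s$ is even in all its monomials, then only even powers occur. For integers $D,J\ge0$ there is $C=C(D,J,g)$ such that if $\Phi$ has type $(D,q,M)$, then $|a_j(\Phi)|\le CMq^C$ for $j<J$, and
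\[
\Big|\E[\Phi]-\sum_{-D\le j<J}a_j(\Phi)n^{-j}\Big|\le CMq^Cn^{-J}\qquad\text{for all }n\ge2 .
\]
\end{prop}

\begin{proof}
We use the method of \cite{CGTvH}. Constants in this proof depend only on $D,J,g$. Put $Z_B=\int\Phi\,\delta_B(R)$. By Lemmas \ref{lem:tail} and \ref{lem:dim}(3), for large $n$ with $n\ge B^2$,
\[
|\zeta\E[\Phi]-Z_B|\le Mn^{D+Cq-B/6}\zeta(1;n).
\]
Take $B=C_1q$, with $C_1$ so large that this is $O(Mn^{-J})$. Put $\ell=q+4gB$. By \S\ref{sec:wg}, for $n>\ell$,
\[
n^{-D}Z_B=\frac{p(1/n)}{b(1/n)},\qquad b(t)=\prod_{j=1}^\ell(1-j^2t^2)^{2g\ell},
\]
where $p$ is a Laurent polynomial of top degree $d\ll q^2$.

Let $n_1=C_2q^4$ with $C_2$ a large integer. Then $|b|\asymp1$ on the complex disc $|t|\le2/n_1$, and $n^{-D}Z_B=O(M)$ for $n\ge n_1$. So $p$ is a polynomial, and $p(1/n)=O(M)$ for $n\ge n_1$. Let $\|\cdot\|$ be the supremum on $[0,1/n_1]$. Markov's inequality states that $\|p'\|\le2d^2n_1\|p\|$. Every point of the interval is within $1/2n_1^2$ of some $1/n$ with $n\ge n_1$. Hence
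\[
\|p\|\le O(M)+d^2\|p\|/n_1,
\]
and so $\|p\|=O(M)$ if $C_2$ is large enough.

By repeated use of Markov's inequality for $p$, and Cauchy's estimates for $1/b$, the derivatives of $p/b$ of order at most $D+J$ are $O(Mq^{O(1)})$ on $[0,1/n_1]$. Taylor's theorem now gives the required expansion for $\zeta\E[\Phi]$ when $n\ge n_1$. The case $\Phi=1$ expands $\zeta$ to all orders, with leading term $1$, and we divide by it. For $n<n_1$ the estimate holds after enlarging $C$, because then $n\ll q^4$.

If $k+s$ is always even, then $Z_B$ is an even function of $n$, by \eqref{eq:wg} and the evenness of $\delta_B$. This applies in particular to $\Phi=1$, and the parity statement follows.
\end{proof}

\subsection{A spectral gap}

The next lemma and its proof follow the treatment of proper powers in \cite{MPvH}.

\begin{lem}\label{lem:powers}
For each finite $S\subset\Gamma$ there is $C$ such that for all $p\ge2$ and all non-negative functions $f_1,\dots,f_p$ supported in $S$,
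\[
\sum_{u\neq\id\text{ a proper power}}(f_1*\dots*f_p)(u)\le p^C\prod_i\|\reg(f_i)\|.
\]
\end{lem}

\begin{proof}
Fix $o\in\mathbb H^2$. Suppose that $u=s_1\cdots s_p\ne\id$ with $s_i\in S$, and that $u=u_0^k$ with $k\ge2$. Comparing translation lengths shows that $k\ll p$. Let $y$ be the projection of $o$ to the axis of $u$. Choose $b\in\Gamma$ with $bo$ at bounded distance from $y$, and put $v=b^{-1}u_0b$.

The broken geodesic $o,y,uy,uo$ has right angles, and its middle side is at least as long as the systole. It is therefore a uniform quasi-geodesic. So in the list
\[
o,\quad bo,\quad bvo,\quad bv^2o,\quad bv^ko,
\]
each point after the first is at bounded distance from the geodesic joining the previous point to $uo$. A path of length $O(p)$ passes within $O(\log p)$ of every point of the geodesic between its ends \cite[III.H.1.6]{BH}. We apply this four times in succession to what remains of the path $t\mapsto s_1\cdots s_to$. This gives times $t_1\le t_2\le t_3\le t_4$ at which the partial products are $be_1$, $bve_2$, $bv^2e_3$ and $bv^ke_4$, where the $e_i$ have word length $O(\log p)$.

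There are $p^{O(1)}$ choices of $k$, the $t_i$ and the $e_i$. Fix one, and let $h_1,\dots,h_5$ be the convolutions of the $f_i$ over the five time intervals. The contribution of this choice is at most
\[
\sum_{b,v}h_1(be_1)\,h_2(e_1^{-1}ve_2)\,h_3(e_2^{-1}ve_3)\,h_4(e_3^{-1}v^{k-2}e_4)\,h_5(e_4^{-1}b^{-1}).
\]
Bound $h_4$ by its $\ell^2$ norm, and use Cauchy--Schwarz in $b$ and in $v$. The result is at most $\prod_j\|h_j\|_{\ell^2}\le\prod_i\|\reg(f_i)\|$.
\end{proof}

For $x\in G^{2g}$, let $\Ad_x$ be the orthogonal representation $w\mapsto\Ad(w(x))$ of $\F$ on $\mathfrak g$. We extend representations to matrices over $\R[\F]$, and we view $\reg$ as a representation of $\F$ too.

\begin{prop}\label{prop:gap}
Let $H=JJ^*$, where $J$ is a fixed matrix over $\R[\F]$, and suppose that $\reg(H)\ge\epsilon>0$. If $h$ is a fixed smooth function that vanishes on a neighborhood of $[\epsilon,\infty)$, then
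\[
\E[\Tr h(\Ad_xH)]=O(n^{-2}).
\]
\end{prop}

\begin{proof}
Let $\Lambda>\epsilon$ bound the norm of $H$ in all unitary representations. Put $z=1-H/\Lambda$ and $\theta=1-\epsilon/\Lambda$, so that $\|\reg(z)\|\le\theta$. It suffices to show that $\E[\Tr f(\Ad_xz)]=O(n^{-2})$ for smooth $f$ vanishing near $[-\theta,\theta]$.

First let $f$ be a polynomial of degree at most $q$ with $|f|\le1$ on $[-1,1]$. We have $\Tr\Ad_x(w)=\Tr w\Tr w^{-1}-1$. So $\Tr f(\Ad_xz)$ is a trace polynomial of type $(2,O(q),O(1))$ that satisfies the parity condition. By Proposition \ref{prop:poly},
\[
\E[\Tr f(\Ad_xz)]=n^2\nu_{-2}(f)+\nu_0(f)+O(q^Cn^{-2}),\qquad|\nu_j(f)|\ll q^C,
\]
where $\nu_{-2}$ and $\nu_0$ are linear. The Chebyshev coefficients of a smooth function decay faster than any power. So the $\nu_j$ extend to distributions supported in $[-1,1]$, and the expansion holds for every fixed smooth $f$, with error $O(n^{-2})$.

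By \cite[\S4]{CGTvH}, a compactly supported distribution $\nu$ is supported in $[-\theta,\theta]$ provided that
\begin{equation}\label{eq:growth}
\limsup_{p\to\infty}|\nu(t^p)|^{1/p}\le\theta .
\end{equation}
It remains to check this for $\nu_{-2}$ and $\nu_0$. Project $z$ to $\Gamma$, and let $z^p(u)$ be the matrix coefficient of $u\in\Gamma$ in $z^p$. Corollary \ref{cor:moments} gives
\[
\nu_{-2}(t^p)=\Tr z^p(\id),\qquad\nu_0(t^p)=\sum_u\omega(u)\Tr z^p(u),
\]
where $\omega(\id)=-1$, and $\omega(v^k)=k-1$ for primitive $v$ and $k\ge1$.

Put $f_p(u)=\|z^p(u)\|_{\rm HS}$. Then $\|f_p\|_{\ell^2}\ll\theta^p$, which takes care of $u=\id$. On the support of $f_p$ we have $\omega\ll p$. The group $\Gamma$ has the rapid decay property \cite{Jol}: if $f$ is supported in a ball of radius $r\ge1$, then $\|\reg(f)\|\le Cr^C\|f\|_{\ell^2}$. Hence $\|\reg(f_s)\|\le Cs^C\theta^s$, with $C$ independent of $s$. Fix $s$ and write $p=js+r$ with $0\le r<s$. Then $f_p\le f_s^{*j}*f_r$ pointwise, so Lemma \ref{lem:powers} gives
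\[
\limsup_{p\to\infty}\Big(\sum_{u\neq\id\text{ a proper power}}f_p(u)\Big)^{1/p}\le(Cs^C)^{1/s}\theta .
\]
Letting $s\to\infty$ proves \eqref{eq:growth}.
\end{proof}

\section{Integration by parts}\label{sec:ibp}

\subsection{Setup and motivation}

Fix an admissible tuple and words $w_i\in\F$ representing the $\gamma_i$. Then $W=(w_1,\dots,w_m)$ is defined on all of $G^{2g}$. The aim of this section is the following regularity statement.

\begin{thm}\label{thm:reg}
Fix an integer $k\ge1$ and $\epsilon>0$.
\begin{enumerate}
\item Uniformly in $t>0$ and in the smooth class function $f$ on $G^m$ with $|f|\le1$,
\[
\E\big[((1-S_t)^kf)(W)\big]=O(t^k+n^{-2}).
\]
\item Uniformly in the conjugation-invariant Borel set $A\subset G^m$,
\[
\PP(W\in A)\le e^{n^\epsilon}\mu(A)+O(n^{-2}).
\]
\end{enumerate}
\end{thm}

As in Malliavin calculus, we move derivatives off the test function by lifting vector fields from $G^m$. The lifts must preserve the relation $R=I$, and they must move each $w_i$ in a prescribed way up to conjugation. This is a linear system over the group ring. We first solve it in the regular representation, and then use Proposition \ref{prop:gap} to solve it in $\Ad_x$ with high probability.

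\subsection{The Fox Jacobian}

The Fox derivatives $\partial_e:\F\to\Z[\F]$ are defined by $\partial_ee'=\delta_{ee'}$ on generators and $\partial_e(uv)=\partial_eu+u\,\partial_ev$. If the generators move with velocities $\dot x_e=X_ex_e$, where $X_e\in\mathfrak g$, then
\begin{equation}\label{eq:fox}
\dot w=\Big(\sum_e\Ad_x(\partial_ew)X_e\Big)w .
\end{equation}
Define a matrix $J$ with rows $0,\dots,m$. It has one column for each generator $e$, and one for each $j\in\{1,\dots,m\}$. Its entries are
\[
J_{0e}=\partial_eR,\qquad J_{0j}=0,\qquad J_{ie}=\partial_ew_i,\qquad J_{ij}=\delta_{ij}(w_i-1)\qquad(i\ge1).
\]
Put $H=JJ^*$.

\begin{prop}\label{prop:invert}
The operator $\reg(H)$ is invertible.
\end{prop}

\begin{proof}
Suppose not, and pass to an ultrapower of $\reg$. This is a unitary representation $\pi$ of $\Gamma$ with $\|\pi(a)\|\le\|\reg(a)\|$ for all $a\in\C[\Gamma]$, in which some $v=(v_0,\dots,v_m)\ne0$ satisfies $\pi(J^*)v=0$. Thus $\pi(\gamma_i)v_i=v_i$ for $i\ge1$, and for every generator $e$,
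\begin{equation}\label{eq:kernel}
\pi(\partial_eR)^*v_0+\sum_{j\ge1}\pi(\partial_ew_j)^*v_j=0 .
\end{equation}

We claim that for $i,j\ge1$ and $u\in\Gamma$,
\begin{equation}\label{eq:mixing}
\langle\pi(u)v_j,v_i\rangle=0\quad\text{unless $i=j$ and $u\in\langle\gamma_i\rangle$.}
\end{equation}
Put $\gamma'=u\gamma_ju^{-1}$. If $\gamma'$ commutes with $\gamma_i$, then $\gamma'=\gamma_i^{\pm1}$, since both are primitive. Admissibility then gives $i=j$. Moreover $u$ preserves the axis of $\gamma_i$, so $u\in\langle\gamma_i\rangle$.

Otherwise $\gamma_i$ and $\gamma'$ freely generate a free group, because two-generator subgroups of $\Gamma$ are free. The elements $\gamma_i^k\gamma'^k$, $1\le k\le K$, then form a free family. So their average has norm at most $2/\sqrt K$ in $\reg$ \cite{Haa}, and hence in $\pi$. But $\langle\pi(\gamma_i^k\gamma'^k)\pi(u)v_j,v_i\rangle=\langle\pi(u)v_j,v_i\rangle$ for every $k$. Letting $K\to\infty$ proves \eqref{eq:mixing}.

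Suppose that $v_i\ne0$ for some $i\ge1$, and normalize so that $\|v_i\|=1$. Put $\beta(u)=\langle\pi(u)v_0,v_i\rangle$. This is a function on $\langle\gamma_i\rangle\backslash\Gamma$. It is square-summable there, by \eqref{eq:mixing} and Bessel's inequality. Lift the one-vertex cell structure of $\Sigma_g$ to the open annulus $\langle\gamma_i\rangle\backslash\mathbb H^2$. The faces are indexed by $\langle\gamma_i\rangle\backslash\Gamma$, so $\beta$ is a square-summable $2$-chain. Applying $\pi(u)$ to \eqref{eq:kernel} and pairing with $v_i$ gives
\[
\sum_p(\partial_eR)(p)\,\beta(up^{-1})=-\sum_p(\partial_ew_i)(p)\,\mathbf 1\{up^{-1}\in\langle\gamma_i\rangle\}.
\]
This says that $-\partial\beta$ is the closed edge path that spells $w_i$ from the base vertex.

In particular, $\beta$ takes equal values on the two sides of all but finitely many edges. The dual graph is connected and locally finite, so removing those edges leaves finitely many components. On each of them $\beta$ is constant, and on the infinite ones it is zero. So $\beta$ is a finite chain. This is impossible, because the path generates the first homology of the annulus.

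Hence $v_1=\dots=v_m=0$. The same computation now shows that $u\mapsto\langle\pi(u)v_0,v_0\rangle$ is a $2$-chain on $\mathbb H^2$ with zero boundary, so it is constant. Then $v_0$ is a non-zero invariant vector of $\pi$. This contradicts the non-amenability of $\Gamma$.
\end{proof}

\subsection{Construction of the vector fields}

Choose $\epsilon_0>0$ with $\reg(H)\ge3\epsilon_0$, and put
\[
\UU=\{x\in G^{2g}:\text{all eigenvalues of }\Ad_xH\text{ exceed }\epsilon_0\}.
\]
Choose a smooth $h_0\ge0$ that equals $1$ on $[0,\epsilon_0]$ and $0$ on $[2\epsilon_0,\infty)$. Choose a smooth real $h_1$ with $h_1(s)=1/s$ for $s\ge\epsilon_0$.

For $a\in\R[\F]$, let $\|a\|_*$ be the supremum of its norms in all unitary representations. A \emph{rapid series} is a series $a=\sum_{q\ge1}a_q$ in which $a_q\in\R[\F]$ is supported on words of length $O(q)$, and $\|a_q\|_*$ decays faster than any power of $q$. Chebyshev expansion makes the entries of $h_0(H)$ and $J^*h_1(H)$ into rapid series, independent of $n$. A linear expression in the coefficients of a rapid series always means the sum over $q$ of that expression for $a_q$.

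Suppose that $\Phi$ is a polynomial of degree at most $q$ on $G^{2g}$. By Bernstein's inequality, its derivative along $x_e\mapsto e^{t\xi}x_e$ is again such a polynomial, and it is bounded by $q\|\Phi\|_\infty$. So all the series below converge, together with all their derivatives.

For $1\le i\le m$, let $(c_{ei})_e$ and $(y_{ji})_j$ be the entries of column $i$ of $J^*h_1(H)$. Define a vector field $V_{i,\xi}$ on $G^{2g}$ by
\[
\dot x_e=(\Ad_x(c_{ei})\xi)\,x_e .
\]
On $\UU$, the operator $\Ad_x(JJ^*h_1(H))$ is the identity. By \eqref{eq:fox}, along $V_{i,\xi}$ and on $\UU$,
\begin{equation}\label{eq:lift}
\dot R=0,\qquad\dot w_j=\delta_{ij}\,\xi w_j+[\Ad_x(y_{ji})\xi,\,w_j].
\end{equation}

To compute the divergence, put
\[
\Theta(u)=\sum_\xi[\xi,\Ad_x(u)\xi]=\Tr(u^{-1})\,u-\Tr(u)\,u^{-1}\in\mathfrak g\qquad(u\in\F),
\]
where the second equality follows from \eqref{eq:magic}. By invariance of the inner product,
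\begin{equation}\label{eq:theta}
\sum_\xi\langle[\Ad_x(u)\xi,Y],\xi\rangle=\langle\Theta(u),Y\rangle\qquad(Y\in\mathfrak g).
\end{equation}
By \eqref{eq:fox} and \eqref{eq:theta}, the field $\dot x_e=(\Ad_x(w)\xi)x_e$, for a single $e$ and $w$, has divergence $\sum_p(\partial_ew)(p)\langle\Theta(p),\Ad_x(w)\xi\rangle$. Therefore
\begin{equation}\label{eq:div}
\dv V_{i,\xi}=\sum_{e,w,p}c_{ei}(w)\,(\partial_ew)(p)\,\langle\Theta(w^{-1}pw),\xi\rangle .
\end{equation}

If $u\in N$, then $\Theta(u)$ vanishes on $\HH$. It will be important to discard such terms, so we define
\begin{align*}
A_i&=\sum_{e,w}\sum_{p\notin N}c_{ei}(w)(\partial_ew)(p)\,\Theta(w^{-1}pw),\\
B_i&=A_i+\sum_{u\notin N}y_{ii}(u)\,\Theta(u),\\
T&=\sum_{u\notin N}\tau(u)\,(\Tr u\Tr u^{-1}-1).
\end{align*}
Here $\tau$ is the sum of the diagonal entries of $h_0(H)$.

\begin{lem}\label{lem:series}
The $q$th terms of the series $A_i$, $B_i$ and $T$ are bounded on $G^{2g}$ by $n^{O(1)}M_q$, where $M_q$ is independent of $n$ and decays faster than any power of $q$.
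\end{lem}

\begin{proof}
By a \emph{coefficient} we mean a function $\langle\pi(\cdot)v,v'\rangle$ on $\F$, where $\pi$ is unitary and $v,v'$ are unit vectors. The function $\mathbf 1_N$ is a coefficient, and so are the entries of $u(x)^{\pm1}$ as functions of $u$. Products of coefficients are coefficients. Since $|\sum_ua(u)\varphi(u)|\le\|a\|_*$ for a coefficient $\varphi$, this settles $T$ and $B_i-A_i$.

For $A_i$ it suffices to prove the following. If $a$ is supported on words of length at most $q$ and $\varphi_1,\varphi_2$ are coefficients, then
\[
\Big|\sum_{w,p}a(w)(\partial_ew)(p)\varphi_1(p)\varphi_2(w)\Big|\le q\|a\|_* .
\]
Write $\varphi_1=\langle\pi(\cdot)v,v'\rangle$. Add to $\pi$ a trivial summand, spanned by a unit vector $\Omega$. Let $r_t$ be the rotation by the angle $t$ in the plane of $\Omega$ and $v$, so that $r_0'\Omega=v$. Define a unitary representation $\pi_t$ of $\F$ by replacing $\pi(e)$ with $r_t\pi(e)$. Then
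\[
t\mapsto\sum_wa(w)\langle\pi_t(w)\Omega,v'\rangle\varphi_2(w)
\]
is a trigonometric polynomial of degree at most $q$, bounded by $\|a\|_*$. Its derivative at $0$ is the sum in question, and Bernstein's inequality applies.
\end{proof}

We have $h_0(\reg H)=0$, so $\sum_{u\in N}\tau(u)=0$. Hence $T=\Tr h_0(\Ad_xH)\ge0$ on $\HH$. Together with Proposition \ref{prop:gap}, this gives
\begin{equation}\label{eq:T}
\HH\cap\{T<1\}\subset\UU,\qquad\E[T]=O(n^{-2}).
\end{equation}

\subsection{Counting powers of $n$}

The \emph{order} of the monomial \eqref{eq:monomial} is $k+\#\{i:w_i\in N\}$. By Corollary \ref{cor:moments}, a fixed monomial of order at most $0$ has bounded expectation.

Let $\T$ be the set of sums $\Phi=\sum_{q\ge1}\Phi_q$ with the following properties. Each $\Phi_q$ is a linear combination of monomials of order at most $0$. For some $D$ independent of $q$, it has type $(D,Dq,M_q)$, where $M_q$ decays faster than any power of $q$.

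The set $\T$ is an algebra closed under complex conjugation, and $T\in\T$ by Lemma \ref{lem:series}. For $\Phi\in\T$ we have $a_j(\Phi_q)=0$ when $j<0$. So Proposition \ref{prop:poly} with $J=0$ gives $|\E[\Phi]|\le\sum_qCM_qq^C=O(1)$. Applying this to powers of $|\Phi|^2$, we obtain
\begin{equation}\label{eq:Tmoments}
\E|\Phi|^p=O_{\Phi,p}(1)\qquad(\Phi\in\T,\ 1\le p<\infty).
\end{equation}

\begin{lem}\label{lem:order}
Let each of $O_\xi$ and $O'_\xi$ be one of the following operators: $V_{i,\xi}$, multiplication by $\langle A_i,\xi\rangle$, or multiplication by $\langle B_i,\xi\rangle$. If $\Phi,\Psi\in\T$, then
\[
\frac1n\sum_\xi O'_\xi O_\xi\Phi\in\T\qquad\text{and}\qquad\frac1n\sum_\xi(O_\xi\Phi)(O'_\xi\Psi)\in\T .
\]
\end{lem}

\begin{proof}
Expand all the series, and group the terms by the sum $q$ of their indices. Word lengths remain $O(q)$. Each derivative costs a factor $O(q)$, and each sum over a basis of $\mathfrak g$ costs a factor $n^2$. With Lemma \ref{lem:series}, this gives the required supremum bounds. It remains to show that the sums over $\xi$ are trace polynomials of order at most $1$, in which the exponent of $n$ drops by at most one.

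By linearity, we may assume that $\Phi$ and $\Psi$ are monomials of order at most $0$. We may also assume that each operator is either a field $\dot x_e=(w\xi w^{-1})x_e$, or multiplication by $\Tr(u^{-1})\Tr(u\xi)$ with $u\notin N$. Along such a field, the derivative of a word $v$ is a signed sum of terms $p\xi p^{-1}v$. So the derivative of $\Tr v$ is a signed sum of terms $\Tr(v'\xi)$ with $v'$ conjugate to $v$. For both kinds of operator, then, $O_\xi\Phi$ is a linear combination of terms
\[
\Xi\,\Tr(v\xi),\qquad\text{where $\Xi\Tr v$ is a monomial of order at most $0$.}
\]
Applying $O'_\xi$ to such a term, or multiplying it by $O'_\xi\Psi$, gives terms of two kinds.

The first kind is $\Xi'\Tr(v'\xi)\Tr(v\xi)$, where $\Xi'\Tr v'\Tr v$ has order at most $0$. By \eqref{eq:magic}, its sum over $\xi$ is $\Xi'(-\Tr(v'v)+\frac1n\Tr v'\Tr v)$. This has order at most $1$.

The second kind is $\Xi\Tr(p\xi p^{-1}v\xi)$. Its sum over $\xi$ is $\Xi(-\Tr p\Tr(p^{-1}v)+\frac1n\Tr v)$. If both $p$ and $p^{-1}v$ lie in $N$, then so does $v$. So this also has order at most $1$.
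\end{proof}

\subsection{Proof of Theorem \ref{thm:reg}}

Call a smooth invariant function or vector field on $G^{2g}$ \emph{localized} if its support meets $\HH$ only inside $\UU$. If $V$ is a localized vector field along which $\dot R=0$ on $\UU$, then
\begin{equation}\label{eq:divzero}
\E[\dv V]=0 .
\end{equation}
To see this, note that the compact set $\operatorname{supp}V\setminus\UU$ misses $\HH$. Multiply $V$ by a smooth class function of $R$ that equals $1$ near $I$ and has small support. This does not change $\dv V$ on $\HH$, and now $\dot R=0$ everywhere. Then $\int Q_t(R)\dv V=0$ for all $t$, and \eqref{eq:sengupta} gives \eqref{eq:divzero}.

Let $F$ be a smooth class function on $G^m$. Define $\nabla_iF\in\mathfrak g$ by requiring that $\langle\nabla_iF,\xi\rangle$ be the derivative of $F$ along $U_i\mapsto e^{t\xi}U_i$. Conjugating $U_i$ conjugates $\nabla_iF$, while conjugating any other coordinate leaves it unchanged. So by \eqref{eq:lift} and \eqref{eq:theta}, on $\UU$,
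\begin{align*}
V_{i,\xi}(F(W))&=\langle\nabla_iF(W),\xi\rangle,\\
\sum_{i,\xi}V_{i,\xi}\langle\nabla_iF(W),\xi\rangle&=\Delta F(W)+\sum_{i,u}y_{ii}(u)\langle\Theta(u),\nabla_iF(W)\rangle .
\end{align*}
Also, $\dv V_{i,\xi}=\langle A_i,\xi\rangle$ on $\HH$ by \eqref{eq:div}. Define the operators
\[
Y_{i,\xi}=V_{i,\xi}+\langle B_i,\xi\rangle,\qquad\D=\frac1n\sum_{i,\xi}\big(V_{i,\xi}+\langle A_i,\xi\rangle\big)Y_{i,\xi}.
\]
Let $\Phi$ be localized. Applying \eqref{eq:divzero} to the field $\Phi\sum_{i,\xi}\langle\nabla_iF(W),\xi\rangle V_{i,\xi}$ gives
\begin{equation}\label{eq:ibp1}
\E[\Phi\,\Delta F(W)]=-\sum_{i,\xi}\E\big[(Y_{i,\xi}\Phi)\langle\nabla_iF(W),\xi\rangle\big].
\end{equation}
Applying it next to the field $F(W)\sum_{i,\xi}(Y_{i,\xi}\Phi)V_{i,\xi}$ gives
\begin{equation}\label{eq:ibp2}
\E[\Phi\,LF(W)]=\E[F(W)\,\D\Phi].
\end{equation}
These two fields and the function $\D\Phi$ are invariant, because the sums over $\xi$ do not depend on the orthonormal basis. In particular, $\D\Phi$ is again localized.

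Fix a smooth $\eta:\R\to[0,1]$ that equals $1$ on $(-\infty,\frac14]$ and $0$ on $[\frac12,\infty)$. Put $\psi=\eta(T)^2$. By \eqref{eq:T}, $\psi$ is localized and
\begin{equation}\label{eq:psi}
\E[1-\psi]=O(n^{-2}).
\end{equation}
Since $\D$ is a differential operator of second order, for any smooth $\beta$ we have
\[
\D(\beta(T)\Phi)=\beta(T)\D\Phi+\beta'(T)[\D,T]\Phi+\tfrac12\beta''(T)[[\D,T],T]\Phi .
\]
Both $\D$ and multiplication by $T$ preserve $\T$, by Lemma \ref{lem:order}. By induction, $\D^k\psi=\sum_{j\le2k}(\eta^2)^{(j)}(T)\,\Phi_{k,j}$ with $\Phi_{k,j}\in\T$. Now \eqref{eq:Tmoments} and \eqref{eq:ibp2} give
\begin{equation}\label{eq:sobolev}
|\E[\psi\,L^kF(W)]|\ll_k\|F\|_\infty .
\end{equation}
We have $(1-S_t)^kf=(-L)^kF$, where $F=(\int_0^tS_s\,ds)^kf$ is bounded by $t^k$. So (1) follows from \eqref{eq:psi} and \eqref{eq:sobolev}.

We turn to (2). Let $\rho$ be the conjugation-invariant measure on $G^m$ with $\int F\rho=\E[\psi F(W)]$ for all class functions $F$. By \eqref{eq:sobolev}, every $\Delta^k\rho$ is a finite measure, so $\rho$ is a smooth function. We have $\sum_{i,\xi}(Y_{i,\xi}\psi)^2\le n\psi Z$, where $C$ is a suitable constant and
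\[
Z=\frac Cn\sum_{i,\xi}\big((V_{i,\xi}T)^2+\langle B_i,\xi\rangle^2\big).
\]
By Lemma \ref{lem:order}, $Z\in\T$.

Let $\theta>1$, and let $\beta$ be smooth with $0\le\beta\le\mathbf 1_{(\theta,\infty)}$. Use \eqref{eq:ibp1} with $\Phi=\psi$ and $F=\int_\theta^\rho\beta(s)\,ds/s$. By Cauchy--Schwarz,
\[
\int\beta(\rho)\frac{|\nabla\rho|^2}\rho=-\int\rho\,\Delta F\le\Big(n\,\E[Z\mathbf 1_{\rho(W)>\theta}]\Big)^{1/2}\Big(\int\beta(\rho)^2\frac{|\nabla\rho|^2}\rho\Big)^{1/2}.
\]
Using $\beta^2\le\beta$ and letting $\beta$ increase to $\mathbf 1_{(\theta,\infty)}$, we obtain
\[
\frac1n\int_{\rho>\theta}\frac{|\nabla\rho|^2}\rho\le\E[Z\mathbf 1_{\rho(W)>\theta}].
\]

The function $f=(\sqrt\rho-\sqrt\theta)_+$ vanishes outside a set of measure at most $1/\theta$. So Jensen's inequality gives $\Ent(f^2)\ge\log\theta\int f^2$. Also $f^2\ge\rho/4$ wherever $\rho>4\theta$. By \eqref{eq:lsi},
\[
\int_{\rho>4\theta}\rho\le\frac4{\log\theta}\,\E[Z\mathbf 1_{\rho(W)>\theta}].
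\]
Put $p(\theta)=\PP(\rho(W)>\theta)$. By \eqref{eq:Tmoments}, the last expectation is at most $n^{\epsilon/2}p(\theta)+O(n^{-2})$. Together with \eqref{eq:psi}, this gives
\[
p(4\theta)\le8n^{-\epsilon/2}p(\theta)+O(n^{-2})\qquad\text{whenever }\log\theta\ge n^\epsilon/2 .
\]
Iterating $\lceil4/\epsilon\rceil$ times shows that $p(e^{n^\epsilon})=O(n^{-2})$. Finally,
\[
\PP(W\in A)\le\int_{A\cap\{\rho\le e^{n^\epsilon}\}}\rho+p(e^{n^\epsilon})+\E[1-\psi],
\]
and (2) follows. \qed

\section{Proof of main theorem}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:main}}

We may assume that $n$ is large. Let $c$ be as in Theorem \ref{thm:char}, and put
\[
\epsilon=\tfrac1{40}\min(c,1),\qquad t=n^{-\epsilon},\qquad B=\lfloor n^{3\epsilon}\rfloor,\qquad k=\lceil2/\epsilon\rceil .
\]
Define the real class function
\[
\sigma=\sum_{|\lambda|\le2B}\E[\chi_\lambda(W)]\,\overline{\chi_\lambda}.
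\]
Then $\E[h(W)]=\int h\sigma$ for every class function $h$ of level at most $2B$.

For $|\lambda|\le2B$, Lemma \ref{lem:dim}(3) gives $n^{|\lambda|/6}\le d_\lambda\le n^{|\lambda|}$. So Theorem \ref{thm:char} bounds the coefficients of $\sigma$ by $d_\lambda^{-c}$. Moreover $(4/t)^{2|\lambda|}\le n^{3\epsilon|\lambda|}\le d_\lambda^{c/2}$. By \eqref{eq:casimir}, \eqref{eq:charLp} and \eqref{eq:glm},
\begin{equation}\label{eq:sigma}
\|\sigma\|_{1+4/t}+\|L^k\sigma\|_2\ll\zeta(c/2;n)^m\ll1 .
\end{equation}

We first identify $\sigma$. Put $B_0=\lceil24/c\rceil$. The terms with $|\lambda|>B_0$ have total $L^2$ norm at most $n^{-cB_0/12}\zeta(c/2;n)^m=O(n^{-2})$. For each of the finitely many $\lambda$ with $0<|\lambda|\le B_0$, the function $\chi_\lambda(W)$ is a fixed trace polynomial whose expectation tends to zero. By Proposition \ref{prop:poly}, that expectation is $b_\lambda/n+O(n^{-2})$ for a constant $b_\lambda$. With $P=\sum_{0<|\lambda|\le B_0}b_\lambda\overline{\chi_\lambda}$, we get
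\[
\|\sigma-1-P/n\|_2=O(n^{-2}),\qquad\|P\|_2=O(1).
\]
It therefore suffices to prove that
\[
\mathcal E:=\sup_f\Big|\E[f(W)]-\int f\sigma\Big|=O(n^{-2}),
\]
where $f$ runs over smooth real class functions with $|f|\le1$. Indeed, $\mathcal E$ is the total variation norm of a conjugation-invariant signed measure, so it also controls all measurable $f$.

Given such an $f$, put $f_1=f-(1-S_t)^kf$. We have $t^k\le n^{-2}$. So by Theorem \ref{thm:reg}(1) and \eqref{eq:sigma}, replacing $f$ by $f_1$ changes both $\E[f(W)]$ and $\int f\sigma$ by $O(n^{-2})$. Expanding the binomial shows that $f_1=S_tf_0$ with $|f_0|\le2^k$.

Write $f_1=h+r$, where $h$ is the part of level at most $B$. Apply \eqref{eq:lsi} for time $t/2$, and \eqref{eq:casimir} for the other $t/2$. This gives
\[
\|r\|_{2+t/2}\le2^ke^{-tB/4},\qquad\text{where }tB\sim n^{2\epsilon}.
\]
Let $A=\{|r|>n^{-2}\}$. H\"older's inequality with \eqref{eq:sigma}, and Chebyshev's inequality with Theorem \ref{thm:reg}(2), give
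\begin{equation}\label{eq:r}
\int(|r|+r^2)|\sigma|=O(n^{-2}),\qquad\PP(W\in A)=O(n^{-2}).
\end{equation}
From now on, functions under $\E$ are evaluated at $W$. We have $\E[h]=\int h\sigma$, and $f_1=h+r$ is bounded. So \eqref{eq:r} and Cauchy--Schwarz give
\[
\Big|\E[f_1]-\int f_1\sigma\Big|=|\E[r]|+O(n^{-2})=|\E[h\mathbf 1_A]|+O(n^{-2})\ll\frac1n\,\E[h^2\mathbf 1_A]^{1/2}+\frac1{n^2}.
\]
The function $h^2$ has level at most $2B$. Using \eqref{eq:r} again, and then the definition of $\mathcal E$ for the test function $4^{-k}f_1^2$, we find
\[
\E[h^2\mathbf 1_A]=\int h^2\sigma-\E[h^2\mathbf 1_{A^c}]=\int f_1^2\sigma-\E[f_1^2]+O(n^{-2})\le4^k\mathcal E+O(n^{-2}).
\]
All these estimates are uniform in $f$. Taking the supremum gives $\mathcal E\ll n^{-1}\mathcal E^{1/2}+n^{-2}$. As $\mathcal E$ is finite, it follows that $\mathcal E=O(n^{-2})$. \qed

\subsection{Proof of Proposition \ref{prop:sharp}}

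Put $u_1=a_1$ and $u_{k+1}=[u_k,b_1]$. The group $\Gamma$ retracts onto the free group $\langle a_1,b_1\rangle$ by sending $a_2\mapsto b_1$, $b_2\mapsto a_1$, and the later generators to $\id$. A non-trivial commutator in a free group is not a proper power \cite{Sch}. Hence $u_k$ is primitive for $k\ge2$. We will use Frobenius' formula $\iint\rho_\lambda([x,y])\,dx\,dy=d_\lambda^{-2}I$.

(1) By Lemma \ref{lem:tail},
\[
\E[\Tr\phi(u_2)]=\zeta^{-1}\sum_\lambda d_\lambda^{3-2g}\iint(\Tr\cdot\chi_\lambda)([x,y])\,dx\,dy\ge\frac1{\zeta n}.
\]
Indeed, every term is non-negative, and the trivial representation contributes $1/n$. So the polynomial $P$ attached to $u_2$ has $\|P\|_2\ge1$ for large $n$. By \eqref{eq:charLp} we have $\|P\|_4=O(1)$, and H\"older's inequality gives $\|P\|_1\gg1$. Now apply Theorem \ref{thm:main}.

(2) For $0<s\le1$, let $E_s\subset G$ be the closed set of matrices within operator distance $s$ of a unit scalar. The group $\U(n)$ is covered by $(C/s)^{n^2}$ balls of radius $s$, with $C$ absolute \cite{Sza}. Hence $\mu(E_s)\ge(s/C)^{n^2}$. The operator $K_\lambda=\iint_{E_s\times E_s}\rho_\lambda([x,y])$ is self-adjoint, because exchanging $x$ and $y$ inverts the commutator. Therefore
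\[
\int_{E_s^4\times G^{2g-4}}Q_t(R)=\sum_\lambda e^{-t\kappa_\lambda}d_\lambda^{5-2g}\Tr(K_\lambda^2)\ge\mu(E_s)^4 .
\]
Apply \eqref{eq:sengupta} to continuous invariant majorants of the indicator of $E_s^4\times G^{2g-4}$. This shows that $\phi(a_1),\phi(b_1)\in E_s$ with probability at least $\zeta^{-1}\mu(E_s)^4$.

For unitary $x,y$ and scalars $z,z'$ we have $\|[x,y]-I\|\le2\|x-z\|\|y-z'\|$. So on this event $\|\phi(u_k)-I\|\le(2s)^k$ for $k\ge2$. Since $\zeta$ is bounded, there is $c_0>0$ such that
\begin{equation}\label{eq:ball}
\PP(\|\phi(u_k)-I\|\le r)\ge(c_0r^{4/k})^{n^2}\qquad(0<r\le1,\ k\ge2,\ n\ge2).
\end{equation}
If the law of $\phi(u_k)$ has a density in $L^p$, then by H\"older's inequality the left side is $O_{n,k,p}(r^{(n^2-1)(1-1/p)})$. When $k\ge6p/(p-1)$, this contradicts \eqref{eq:ball} as $r\to0$.

(3) Let $K\ge2$ be an integer. In terms of the eigenvalues $z_i$, the function
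\[
\chi_0=\prod_{i<j}\frac{z_i^K-z_j^K}{z_i-z_j}
\]
is an irreducible character of dimension $d=K^{n(n-1)/2}$. If $\|U-I\|\le1/4K$, then each factor has modulus at least $K/2$. By \eqref{eq:ball} with $k=16$, for $n\ge4$,
\[
d^{-1}\,\E|\chi_0(\phi(u_{16}))|^2\ge c_1^{n^2}K^{n(n-1)/2-n^2/4}\ge(c_1K^{1/8})^{n^2},
\]
where $c_1>0$ does not depend on $K$ or $n$. The character $|\chi_0|^2$ is a sum of at most $d$ irreducible characters, each of dimension at most $d^2\le K^{n^2}$. One of them has an expectation of modulus at least $(c_1K^{1/8})^{n^2}$. It remains to fix $K$ with $c_1K^{1/8}\ge e$. \qed

\end{document}
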